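\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\II{\mathbb{I}}
\def\CC{\mathcal{C}}
\def\CD{\mathcal{D}}
\def\CM{\mathcal{M}}
\def\CN{\mathcal{N}}
\def\CT{\mathcal{T}}
\def\CW{\mathcal{W}}
\def\CX{\mathcal{X}}
\def\CY{\mathcal{Y}}
\def\g{\mathfrak{g}}
\def\f{\mathfrak{f}}
\def\Fx{F^\times}
\def\HH{{\rm H}}
\def\B{{\rm B}}
\def\BB{\mathbf{B}}
\def\cycle{{\rm cycle}}
\def\MP{{\rm MP}}
\def\Pbar{\overline{P}}
\def\Mbar{\overline{\CM}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

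\title[Polygon cycles and the Bloch--Kriz Hopf algebra]{Polygon cycles span the Bloch--Kriz Hopf algebra in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gangl, Goncharov and Levin attached to a polygon with generic decoration in a field $F$ an explicit element of the Bloch--Kriz Hopf algebra, the cycle of a multiple logarithm. We prove that these elements span the whole Hopf algebra if $F$ is any infinite field of positive characteristic, or a quadratically closed field. This is a sharpened form of Goncharov's universality conjecture for such fields. For an arbitrary infinite field, their span is a Hopf algebra which contains the multiple polylogarithms with arbitrary arguments and the images of the groups $CH^n(F,2n-1)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Polygons and the Hopf algebra of algebraic cycles}
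Let $F$ be a field, and $\CN(F)$ Bloch's differential graded algebra (DGA) of cubical cycles with rational coefficients. Bloch and Kriz \cite{BK} proposed
$$\chi_\cycle(F)=\HH^0\B(\CN(F))$$
as the Hopf algebra of mixed Tate motives over $F$. Here $\B$ is the bar construction.

For distinct $a_1,\dots,a_{m+1}\in\Fx$, Gangl, Goncharov and Levin \cite{GGL} use the triangulations of the polygon $[a_1,\dots,a_{m+1}]$ to write down an element
\begin{equation}\label{Z}
Z[a_1,\dots,a_{m+1}]\in\chi_\cycle(F)
\end{equation}
of weight $m$. It corresponds to the iterated integral $I(0;a_1,\dots,a_m;a_{m+1})$, which is a multiple logarithm. They outline an extension to multiple polylogarithms with generic arguments, and obtain a Hopf subalgebra. They expect that the construction extends to all arguments, and that the resulting subalgebra is all of $\chi_\cycle(F)$. The latter is Goncharov's universality conjecture \cite[Conjecture 17a]{GICM}.

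The coproduct of the bar construction maps $\HH^0$ to $\bigoplus_i\HH^i\otimes\HH^{-i}$. We therefore work with the Hopf algebra $\chi(F)$ obtained by dividing $\HH^*\B(\CN(F))$ by the ideal generated by all classes of non-zero degree. It equals $\chi_\cycle(F)$ as soon as the bar cohomology vanishes in all positive, or in all negative, degrees. Let $L(F)=\bigoplus_{m\geq1}L_m(F)$ be its Lie coalgebra of indecomposables. A positively graded Lie coalgebra is called {\em cofree} if its cohomology vanishes in degrees $\geq2$.

\subsection{The results}
We consider two conditions on an infinite field $F$.
\begin{itemize}
\item[(F)] $F$ has characteristic $p>0$.
\item[(R)] For some prime $\ell\neq{\rm char}\,F$, all polynomials $t^\ell-a$, $a\in F$, split over $F$.
\end{itemize}

\begin{Theorem}\label{main}
Let $F$ be an infinite field satisfying {\rm (F)} or {\rm (R)}.
\begin{enumerate}
\item[(i)] $\HH^i\B(\CN(F))=0$ for $i>0$. In particular $\chi(F)=\chi_\cycle(F)$.
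\item[(ii)] Every element of weight $m\geq1$ in $\chi_\cycle(F)$ is a $\Q$-linear combination of the cycles $Z[a_1,\dots,a_m,1]$ with distinct $a_i\in F\setminus\{0,1\}$.
\item[(iii)] The Lie coalgebra $L(F)/L_1(F)$ is cofree.
\end{enumerate}
\end{Theorem}

So the universality conjecture holds for these fields, and generic multiple logarithms already suffice. Part (iii) is the freeness assertion of Goncharov's conjecture in \cite{GConf}. The Beilinson--Soul\'e vanishing conjecture is not used. For finite $F$ one has $\chi_\cycle(F)=\Q$.

Most of the proof works for every infinite field. Let $\chi^\MP(F)\subset\chi(F)$ be the linear span of $1$ and of the cycles $Z[a_1,\dots,a_m,1]$, and let $P$ be its image in $L(F)$.

\begin{Theorem}\label{all}
Let $F$ be any infinite field.
\begin{enumerate}
\item[(i)] $\chi^\MP(F)$ is a Hopf subalgebra. It contains elements $\II(a_0;a_1,\dots,a_m;a_{m+1})$, defined for all $a_i\in F$, which extend {\rm(\ref{Z})} and satisfy the shuffle, path composition and coproduct formulas of iterated integrals. Thus it contains the multiple polylogarithms with arbitrary arguments.
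\item[(ii)] $\chi^\MP(F)$ contains the image of $CH^n(F,2n-1)$ for all $n\geq1$.
\item[(iii)] If $P/P_1$ is cofree, then the conclusions of Theorem \ref{main} hold for $F$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor}
{\rm (a)} If $F$ has characteristic $0$, every element of positive weight in $\chi_\cycle(F)$ becomes a linear combination of the cycles {\rm(\ref{Z})} after finitely many quadratic extensions.

{\rm (b)} If $F$ is as in Theorem \ref{main} and satisfies Beilinson--Soul\'e vanishing, then $\HH^i(P)_n=CH^n(F,2n-i)_\Q$ for all $i$ and $n$.
\end{Corollary}

We do not prove the universality conjecture for all fields of characteristic $0$. For fields such as $\Q(t)$ or $\C(x,y)$, the missing statement is the hypothesis of Theorem \ref{all}(iii).

\subsection{Earlier work}
Generic iterated integrals were also constructed as cycles by Furusho and Jafari \cite{FJ}. Non-generic cases are treated by Jafari \cite{Ja} and Soud\`eres \cite{So}. Our definition in Section~\ref{integrals} follows the description of the motivic fundamental group by cycle algebras in \cite{EL}.

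The closest result is due to Kupers, Rudenko and Sierra \cite{KRS2}. They prove the universality conjecture for number fields, and have comparable results in transcendence degree one over a finite field. Their proof for number fields uses the known cohomology of arithmetic groups. The fields in Theorem \ref{main} may have any transcendence degree, and their $K$-groups are not known.

Several ideas below are borrowed. The use of the rank filtration to map $K$-theory to polylogarithms comes from \cite{KRS1,KRS2}, and identity (\ref{decomp}) is a form of their decomposition relation. Hyperplane complements were used to construct polylogarithmic cocycles in \cite{HM}. Correlators are due to Goncharov \cite{GCor}, and Lemma \ref{cont} is the counterpart of the specialization rule of \cite{CMRR}. Finally, Charlton, Gangl, Radchenko and Rudenko \cite[Theorem 5]{CGRR} used leading zeros, distribution relations and a Vandermonde argument to show that the iterated truncated cobracket is surjective over quadratically closed fields. Section~\ref{cofree} develops that idea.

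\subsection{Strategy}
The proof has three steps.

\begin{enumerate}
\item[1.] {\bf From polygons to all iterated integrals.} We define iterated integrals through the action of $\Spec\chi(F)$ on the fundamental groupoid of a punctured line. They extend the polygon cycles, and moving the arguments along a line expresses each of them by polygon cycles.

\item[2.] {\bf Cofreeness.} We filter $P/P_1$ by the number of leading zeros. In each range of weights, the associated graded is a quotient of the cofree Lie coalgebra of a quasi-shuffle algebra. To see this we must separate the weights. This is done by Frobenius in case (F), and by the distribution relation in case (R).

\item[3.] {\bf Cocycles modulo weight one.} Killing weight one in $\CN(F)$ amounts to taking homotopy orbits of $K(F)$ under the tensor product with lines. The rank filtration and a generic line show that all resulting cohomology classes are polylogarithmic modulo products. With Step 2, this allows an induction on the weight.
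\end{enumerate}

\subsection{The structure of the paper}
Section~\ref{background} lists the facts about cycle algebras which we use. In Section~\ref{integrals} we define the iterated integrals, and in Section~\ref{compare} we compare them with the polygon cycles. Section~\ref{equations} contains their functional equations and completes Step 1. Steps 2 and 3 are carried out in Sections~\ref{cofree} and~\ref{ktheory}. In Section~\ref{end} we deduce the theorems.

\section{Background on cycle algebras}\label{background}

\subsection{Minimal models}
Our DGAs are graded-commutative over $\Q$, with a weight grading $A=\bigoplus_{n\geq0}A(n)$ such that $A(0)\simeq\Q$. Maps, tensor products and colimits are understood in the homotopical sense.

Adding generators one weight at a time gives a {\em minimal model} $(\Sym V,d)\to A$, with $V=\bigoplus_{n\geq1,\,i\in\Z}V^i(n)$ and $dV\subset\Sym^{\geq2}V$. Let $Q_n(A)$ be the weight $n$ part of the derived indecomposables of $A$. Then
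$$\HH^iQ_n(A)=V^i(n),\qquad \HH^*\B(A)\cong\Sym(V[1]).$$
Define $\chi(A)$ and $L(A)$ as in the introduction. Then $L(A)=V^1$, and the cobracket $\delta$ is, up to sign, the component of $d$ in $\Lambda^2V^1$. Put $G(A)=\Spec\chi(A)$. This is a pro-unipotent group, whose Lie algebra $\g(A)$ has graded pieces $\g_m=L_m^*$.

The {\em symbol} $\chi_m\to\chi_1^{\otimes m}$ is the iterated coproduct. It takes products to shuffle products. An element of $L_m$ has {\em trivial symbol} if the symbol of a lift to $\chi_m$ is a sum of shuffle products of tensors of positive length.

\subsection{Motivic cochains}
Let $X$ be a connected regular affine scheme of finite dimension over a field, and let $\CN(X)=\bigoplus_nR\Gamma(X,\Q(n))$ be its algebra of motivic cochains. We write $\chi(X)$, $L(X)$, $Q_n(X)$, $G(X)$, $\g(X)$ for the objects attached to $\CN(X)$. We use the following standard facts; see \cite[\S\S14, 16]{CD} and \cite{EL,MVW}, and \cite{Pu} for (N4).

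\begin{enumerate}
\item[(N1)] For a field, $\CN$ is equivalent to Bloch's algebra. It commutes with filtered colimits of rings. One has $L_1(X)=\mathcal O(X)^\times_\Q$; the class of a unit $f$ is written $\log f$. By Quillen's theorem, $\CN(\F_p)\simeq\Q$.
\item[(N2)] The Chern character is a natural equivalence of $E_\infty$-rings $K(X)_\Q\simeq\bigoplus_n\CN(X)(n)[2n]$.
\item[(N3)] Let $S\subset\mathcal O(X)$ be a finite set whose non-zero differences are units; we call such a set {\em separated}. Put $U_S=\A^1_X\setminus\bigcup_{a\in S}\{t=a\}$. Then $\CN(U_S)$ is the free $\CN(X)$-module on $1$ and the $\log(t-a)$.
\item[(N4)] $\CN(X\times GL_r)$ is the free $\CN(X)$-algebra on cocycles of weights $1,\dots,r$.
\item[(N5)] Let $H\subset W$ be a connected regular divisor with equation $\pi$. Let $\omega$ have degree and weight $1$. There is a map of algebras $\CN(W\setminus H)\to\CN(H)\otimes\Lambda[\omega]$ which extends the restriction $\CN(W)\to\CN(H)$ and sends $\log\pi$ to $\omega$.
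\end{enumerate}

For (N5), let $i$ and $j$ be the inclusions of $H$ and of its complement. The algebra $\bigoplus_nR\Gamma(H,i^*j_*\Q(n))$ receives a map from $\CN(W\setminus H)$. By purity it is free over $\CN(H)$ on $1$ and $\log\pi$. Dually, (N5) gives a homomorphism
\begin{equation}\label{iota}
\iota:\g(H)\times\Q e\longrightarrow\g(W\setminus H),
\end{equation}
where $\iota(e)\in\g_1$ is the order of vanishing along $H$.

\section{Iterated integrals with arbitrary arguments}\label{integrals}

\subsection{The group of a punctured line}
Let $S\subset\mathcal O(X)$ be separated and non-empty. Let $\f_S$ be the free Lie algebra on letters $e_a$, $a\in S$, of weight $1$, and put $e_\infty=-\sum_ae_a$. Let $\Pi_S$ be the group of group-like series in the $e_a$. Its ring of functions is the shuffle algebra of words in $S$.

\begin{Proposition}\label{fibration}
{\rm (a)} The map $\HH^iQ_n(X)\to\HH^iQ_n(U_S)$ is bijective for $i\neq1$. There is an exact sequence
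$$1\to\Pi_S\to G(U_S)\to G(X)\to1,$$
in which $e_a$ is the order of vanishing along $t=a$.

{\rm (b)} For $a\in S\cup\{\infty\}$ there is a unique graded section $s_a$ whose image commutes with $e_a$ and is killed by $\log(t-a)$; for $a=\infty$, by all $\log(t-b)$. If $\xi\in\g_m(X)$ and $m\geq2$, then $s_a\xi$ is the only lift of $\xi$ of weight $m$ which commutes with $e_a$.
\end{Proposition}

\noindent{\bf Proof.}
The map (\ref{iota}) for the divisor $t=a$ gives $s_a$. In particular $\CN(X)\to\CN(U_S)$ has a retraction. By (N3) its cofibre in algebras is $\Q\oplus\Q^S[-1]$, with $\Q^S$ in weight $1$ and zero products. The bar construction of this algebra is the shuffle algebra on $S$, placed in degree $0$. Derived indecomposables preserve cofibre sequences, so we get (a). Uniqueness holds because the centralizer of $e_a$ in $\f_S$ is $\Q e_a$. \qed

\medskip
By uniqueness, the $s_a$ are compatible with base change and with enlarging $S$. If $S\cup\{b\}$ is separated and $b\notin S$, then by construction $s_b$ induces on $U_S$ the section given by the point $b$. For $y\in\chi(U_S)$ we write $y(b)=y\circ s_b\in\chi(X)$, whether or not $b\in S\cup\{\infty\}$.

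\subsection{The definition}
For $g\in G(X)$ put $\gamma_{ab}(g)=s_a(g)^{-1}s_b(g)\in\Pi_S$.

\begin{Definition}
Let $a,b\in S\cup\{\infty\}$, and let $w=a_1\dots a_m$ be a word in $S$. The {\bf iterated integral} $\II(a;w;b)\in\chi_m(X)$ is the coefficient of $e_{a_1}\cdots e_{a_m}$ in $\gamma_{ab}$. Its image in $L_m(X)$ is denoted by $I(a;w;b)$.
\end{Definition}

These elements do not depend on $S$. They satisfy the shuffle formula because $\gamma_{ab}$ is group-like, and the path composition formula because $\gamma_{ab}\gamma_{bc}=\gamma_{ac}$. In weight one, $\II(a;c;b)=\log(b-c)-\log(a-c)$, with the convention $\log0=\log\infty=0$.

We have $\gamma_{ab}(gh)=s_a(h)^{-1}\gamma_{ab}(g)s_b(h)$. Since $s_c(h)$ commutes with $e_c$,
$$s_a(h)^{-1}e_{c_1}\cdots e_{c_r}s_b(h)=\gamma_{ac_1}(h)\,e_{c_1}\,\gamma_{c_1c_2}(h)\cdots e_{c_r}\,\gamma_{c_rb}(h).$$
This gives the coproduct formula of \cite{GFund}:
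\begin{multline}\label{coproduct}
\Delta\II(a_0;a_1\dots a_m;a_{m+1})=\\
\sum_{0=i_0<\dots<i_{r+1}=m+1}\II(a_0;a_{i_1}\dots a_{i_r};a_{m+1})\otimes\prod_{k=0}^r\II(a_{i_k};a_{i_k+1}\dots a_{i_{k+1}-1};a_{i_{k+1}}).
\end{multline}
Hence the cobracket is a sum over the non-empty proper blocks $a_{i+1}\dots a_{j-1}$:
\begin{multline}\label{cobracket}
\delta I(a_0;a_1\dots a_m;a_{m+1})=\\
\sum_{i,j}I(a_0;a_1\dots a_ia_j\dots a_m;a_{m+1})\wedge I(a_i;a_{i+1}\dots a_{j-1};a_j).
\end{multline}
The symbol is obtained by repeatedly deleting a letter $a_i$ and recording the factor $\log(a_{i+1}-a_i)-\log(a_{i-1}-a_i)$.

The last sentence of Proposition \ref{fibration} shows that in weight $\geq2$ the elements $I(a;w;b)$ are {\em affine invariant}: they do not change under $t\mapsto\alpha t+\beta$ with $\alpha$ a unit.

From now on, $P_m\subset L_m(F)$ denotes the span of the $I(a;w;b)$ with all entries in $F$, and $P=\bigoplus_mP_m$. This is a Lie subalgebra in the dual sense: $\delta P\subset\Lambda^2P$. Moreover $P_1=L_1(F)$. We shall see in \S\ref{generic} that this agrees with the notation of the introduction.

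\section{Comparing with the cycles of polygons}\label{compare}

\begin{Proposition}\label{comparison}
For distinct $a_1,\dots,a_m,b\in\Fx$, one has in $\chi(F)$
$$Z[a_1,\dots,a_m,b]=\II(0;a_1\dots a_m;b).$$
\end{Proposition}

\noindent{\bf Proof.}
Purely inseparable extensions do not change rational cycle groups, so we may assume that $F$ is perfect. We let $b$ vary in $U=U_S$, where $S=\{a_1,\dots,a_m\}$.

{\em A model for families.} For $X$ smooth over $F$, let $\CN'(X)(n)$ be the following complex of codimension $n$ cycles on $X\times\A^n\times\square^\bullet$. They are alternating in the cube coordinates and symmetric in those of $\A^n$. Their supports meet $\{x\}\times\A^n\times\Phi$ properly, for every point $x\in X$ and every face $\Phi$.

This presheaf of DGAs contains the cycles which are quasi-finite over $X\times\square^\bullet$, that is, the model of $\CN$ used in \cite{EL}. It also contains the products with $\A^n$ of the fibrewise admissible cycles on $X\times\square^\bullet$. Over a field both inclusions are quasi-isomorphisms, by Suslin's moving lemma and homotopy invariance. This is the equivalence in (N1).

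The first inclusion is a map of complexes of presheaves with transfers. Their cohomology is homotopy invariant, since a cycle over $X\times\A^1$ can be read as a cycle over $X$ with one more cube coordinate. A homotopy invariant presheaf with transfers which vanishes on fields vanishes on all open subsets of $\A^1$ \cite[11.2, 22.4]{MVW}. So $\CN'(U)$ is a model of $\CN(U)$, compatibly with restriction to points.

{\em The family.} Consider a trivalent tree with leaves $a_i$ and root $t$. Each edge $e$ has a cube coordinate $z_e$, and $u_e=1/(1-z_e)$ identifies $\square$ with $\A^1$. The cycle of \cite[\S4]{GGL} has one equation for each leaf:
$$t\prod_eu_e=a_i,$$
where $e$ runs through the path from the root to that leaf. These equations define a closed subscheme which is smooth over $U$. Its fibre at $t=0$ is empty, and its other fibres are the admissible cycles of \cite{GGL}. The formulas for the differentials hold on the generic fibre, hence over $U$.

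For each word $w$ with distinct letters in $S$ we therefore get $Z_w\in\chi(U)$ with $Z_w(b)=Z[w,b]$. If $w$ is not empty, $Z_w(0)=0$. By \cite[\S\S7, 8]{GGL}, $\Delta Z_w$ is a sum of terms $\pm Z_{w'}\otimes(\text{a product of polygon cycles})$. The terms in which no constant polygon occurs are the $Z_{w'}\otimes Z_{w''}$ with $w=w'w''$.

{\em Conclusion.} Constants of positive weight vanish on $\Pi_S$, and $Z_a=\log(1-t/a)$. The shuffle algebra has no primitive elements of weight $\geq2$. By induction, $Z_w$ restricts on $\Pi_S$ to the word $w$. Now evaluate $\Delta Z_w$ on the pair $(s_0(g),\gamma_{0b}(g))$. Only the term $1\otimes Z_w$ survives, so $Z_w(s_b(g))=Z_w(\gamma_{0b}(g))=\II(0;w;b)(g)$. \qed

\section{Functional equations}\label{equations}

\subsection{Correlators and their limits}
For $\xi\in\g_m(X)$ put $v_a(\xi)=s_a\xi-s_\infty\xi\in\f_S$. Since $s_a\xi$ commutes with $e_a$,
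\begin{equation}\label{special}
[s_\infty\xi,e_a]=[e_a,v_a(\xi)].
\end{equation}
Since $s_\infty\xi$ commutes with $e_\infty$, this gives $\sum_av_a(\xi)e_a=\sum_ae_av_a(\xi)$. Hence the {\em correlator}
$$C(x_0,\dots,x_m)=I(\infty;x_0\dots x_{m-1};x_m)$$
is cyclically symmetric. One has $I(a;w;b)=C(w,b)-C(w,a)$. For $m\geq2$ the correlator is affine invariant, and it vanishes if all $x_i$ are equal.

Let $K$ be a field and $Y=\A^1_K\setminus T$, with coordinate $z$, where $T\subset K$ is finite and non-empty. Let $y\in\chi_m(Y)$. Write its symbol modulo $K^\times$ as $\sum c_ww$, where the letter $a$ stands for $\log(z-a)$. This sum is the restriction of $y$ to $\Pi_T$. Pairing with $s_b\xi-s_a\xi\in\f_T$, we find for all $a,b\in\P^1(K)$
\begin{equation}\label{values}
y(b)-y(a)=\sum c_w\,I(a;w;b)\qquad\text{in }L_m(K).
\end{equation}

\begin{Lemma}\label{cont}
Let $m\geq2$, and let $x_0,\dots,x_m\in\mathcal O(Y)$ form a separated set. Suppose that the $x_i$ are regular at $c\in\P^1(K)$, and that their values at $c$ are not all equal. Then
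$$C(x_0,\dots,x_m)(c)=C(x_0(c),\dots,x_m(c)).$$
\end{Lemma}

\noindent{\bf Proof.}
We may assume $c\notin Y$. Let $S$ be the set of the $x_i$, and $S_c$ the set of their values at $c$. The complement of their graphs in $\A^1\times(Y\cup\{c\})$ is the union of $U_S$ and the divisor $U_{S_c}$. So (\ref{iota}) gives $\iota:\g(U_{S_c})\times\Q e\to\g(U_S)$. Looking at units, we see that $\iota(e)$ lies over $e_c\in\g(Y)$, and that
$$\iota(e_b)=\sum_{x\in S,\ x(c)=b}e_x\qquad(b\in S_c).$$

Let $\xi\in\g_m(K)$. The element $\iota(s_\infty\xi)$ commutes with $\iota(e)$ and with $e_\infty$. By Proposition \ref{fibration}(b), applied twice, it equals $s_\infty s_c\xi$. Fix $b$, and put $r_x=v_x(s_c\xi)-\iota v_b(\xi)$ for $x(c)=b$. Computing $[\iota s_\infty\xi,\iota e_b]$ in two ways by (\ref{special}), we get
$$\sum_{x(c)=b}r_xe_x=\sum_{x(c)=b}e_xr_x.$$
The coefficients of this element are thus invariant under cyclic rotation of words. Each of its words ends with a letter over $b$, so all of its letters lie over $b$. Take $b=x_m(c)$. It follows that the coefficient of $e_{x_0}\cdots e_{x_{m-1}}$ in $r_{x_m}$ is zero, which is the claim. \qed

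\subsection{Generic polygons suffice}\label{generic}

\begin{Proposition}\label{genspan}
Let $F$ be infinite, and $T\subset F$ a finite set containing $0$ and $1$. Then $P_m$ is spanned by the $I(0;w;1)$ where $w$ has distinct letters outside $T$.
\end{Proposition}

\noindent{\bf Proof.}
Let $P'$ be the span of these elements. For $m=1$ the claim says that a cofinite subset generates $\Fx$. Let $m\geq2$. We show that all correlators lie in $P'$.

Let $x\in F^{m+1}$ be a non-constant tuple. Choose $y\in F^{m+1}$ with distinct entries, such that the numbers $c_{ij}=-(y_i-y_j)/(x_i-x_j)$ are distinct. Here $\{i,j\}$ runs through the pairs with $x_i\neq x_j$. This is possible because the $c_{ij}$ are distinct linear forms in $y$.

Consider the family $C(zx+y)=C(x+y/z)$. By Lemma \ref{cont} its values at $0$ and $\infty$ are $C(y)$ and $C(x)$. Each monomial of its symbol involves $m$ different pairs $\{i,j\}$, because each recorded pair contains the index being deleted. So (\ref{values}) gives
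\begin{equation}\label{decomp}
C(y)-C(x)=\sum\pm\,C(w,0),
\end{equation}
where each $w$ has distinct letters $c_{ij}\neq0$. Thus correlators with distinct entries span all correlators.

In a tuple with distinct entries, replace one entry $a$ by $b$. By cyclic symmetry the correlator changes by some $I(a;w;b)$. By affine invariance this lies in $P'$ for all but finitely many $b$. Any two tuples with distinct entries can be moved in this way to a common third one. So their correlators have the same class $\kappa$ modulo $P'$. The shuffle relation for the words $x_0$ and $x_1\dots x_{m-1}$ gives $m\kappa=0$. \qed

\medskip\noindent{\bf Proof of Theorem \ref{all}(i).}
Let $\chi'\subset\chi(F)$ be the algebra generated by the $\II(a;w;b)$ with entries in $F$. It is a Hopf subalgebra by (\ref{coproduct}). Its indecomposables therefore inject into $L(F)$, with image $P$. So its augmentation ideal $J$ satisfies $J^r/J^{r+1}=\Sym^rP$.

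By Proposition \ref{genspan}, this space is spanned by products of $r$ elements $\II(0;w_i;1)$ in which all letters are distinct and different from $0,1$. By the shuffle formula and Proposition \ref{comparison}, such a product lies in $\chi^\MP(F)$. Descending induction on $r$ in each weight gives $\chi'=\chi^\MP(F)$. \qed

\subsection{The quasi-shuffle relation}
Let $\CW$ be the vector space of words in letters $y_{n,x}$, where $n\geq1$ and $x\in\Fx$. It is a Hopf algebra \cite{Ho} for deconcatenation and the quasi-shuffle product
$$y_{n,x}w*y_{n',x'}w'=y_{n,x}(w*y_{n',x'}w')+y_{n',x'}(y_{n,x}w*w')+y_{n+n',xx'}(w*w').$$
The {\em degree} of $w=y_{n_1,x_1}\dots y_{n_r,x_r}$ is $|w|=\sum n_i$. Let $\CW_d$ be the part of degree $d$.

\begin{Definition}
For a non-empty word $w$ as above, put $a_1=1$ and $a_{i+1}=a_ix_i$. For $k\geq0$ set
$$\tau_k(w)=(-1)^rI(0;\,0^k\,a_1\,0^{n_1-1}\dots a_r\,0^{n_r-1};\,a_{r+1})\in P_{|w|+k}.$$
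\end{Definition}

Thus $\tau_0(w)$ is the multiple polylogarithm $Li_{n_1,\dots,n_r}(x_1,\dots,x_r)$ modulo products. Let $\partial$ be the derivation of concatenation with $\partial y_{n,x}=ny_{n+1,x}$. It is also a derivation of $*$. The shuffle relation with the one-letter word $0$ reads
\begin{equation}\label{shift}
(k+1)\,\tau_{k+1}(w)=-\tau_k(\partial w).
\end{equation}

\begin{Proposition}\label{stuffle}
If $k\geq1$ and $w,w'$ are non-empty, then $\tau_k(w*w')=0$.
\end{Proposition}

\noindent{\bf Proof.}
By (\ref{shift}) it suffices to prove $\tau_0(w*w')=0$ when some letter of $ww'$ has $n\geq2$. Replace the arguments $x_1,\dots,x_r$ of the letters of $ww'$ by variables, and call the result $\Sigma(z_1,\dots,z_r)$.

The element $\Sigma(z_1,\dots,z_r)\in L(F(z_1,\dots,z_r))$ has trivial symbol. Indeed, by (\ref{coproduct}) its symbol is a tensor in the $z_i$ and the $1-\prod_{i\in J}z_i$, with coefficients independent of $F$. So we may take the $z_i$ to be algebraically independent complex numbers. The Hodge multiple polylogarithms obey the same coproduct formula \cite{GFund}, and satisfy the quasi-shuffle relation \cite[Theorem 1.2]{GPer}.

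We now specialize one variable at a time. Put $K=F(z_{j+1},\dots,z_r)$, and suppose that $y=\Sigma(x_1,\dots,x_{j-1},z_j,\dots,z_r)$ has trivial symbol. The entries of its terms are monomials of degree $\leq1$ in $z_j$. So $y$ is defined on a curve $Y\subset\A^1_K$ as above, and $y(x_j)=y(0)$ by (\ref{values}).

Each term of $y$ has the form $\pm(C(v,b)-C(v,0))$. The word $v$ contains the letters $1$ and $0$, so Lemma \ref{cont} applies at every point of $K$. The end point $b$ is the product of all the arguments, and vanishes at $z_j=0$. Hence $y(0)=0$, and
$$\Sigma(x_1,\dots,x_j,z_{j+1},\dots,z_r)=y(x_j)=0.$$
In particular this element has trivial symbol, and the induction continues. \qed

\subsection{Separating the weights}
The following lemma is the only place where (F) or (R) is used.

\begin{Lemma}\label{eigen}
Assume {\rm (F)} or {\rm (R)}. For each $d\geq1$ there are an endomorphism $\varphi$ of $\CW_d$ and pairwise distinct rational numbers $\lambda_k$, $k\geq1$, such that $\tau_k\circ\varphi=\lambda_k\tau_k$.
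\end{Lemma}

\noindent{\bf Proof.}
We define $\varphi$ on letters, and extend it multiplicatively for concatenation.

{\em Case} (F). Let $X$ be a configuration space of distinct points on $\A^1$ over $\F_p$. By (N1) and Proposition \ref{fibration}, $\g(X)$ is an iterated extension of Lie algebras $\f_S$. So it is generated in weight $1$. Frobenius acts on $L_1(X)$ by $p$, hence on $L_m(X)$ by $p^m$. Every iterated integral over $F$ is pulled back from such an $X$. So we can take $\varphi(y_{n,x})=y_{n,x^p}$ and $\lambda_k=p^{d+k}$.

{\em Case} (R). Let $0\in S\subset F$, and let $S'$ be the set of all $\ell$-th roots of elements of $S$. The map $t\mapsto t^\ell$ from $U_{S'}$ to $U_S$ sends $e_0$ to $\ell e_0$, and $e_a$ to $e_{a^\ell}$ for $a\neq0$. By Proposition \ref{fibration}(b) it sends $s_b\xi-s_0\xi$ to $s_{b^\ell}\xi-s_0\xi$ in weight $\geq2$. Compare coefficients and use affine invariance. We can take $\varphi(y_{n,x})=\ell^{n-1}\sum_{u^\ell=x}y_{n,u}$ and $\lambda_k=\ell^{-k}$. \qed

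\section{The Lie coalgebra of polygon cycles modulo weight one}\label{cofree}

Put $\Pbar=P/P_1$, and denote its cobracket by $\overline\delta$.

\begin{Theorem}\label{free}
Assume {\rm (F)} or {\rm (R)}. Then $\HH^i(\Pbar)=0$ for $i\geq2$.
\end{Theorem}

\begin{Example}
For $k\geq2$, formula (\ref{cobracket}) gives
$$\overline\delta\,\tau_k(y_{1,x}\,y_{1,x'})=(-1)^{k+1}\sum_{j=1}^{k-1}Li_{j+1}(x)\wedge Li_{k-j+1}(x').$$
In characteristic $p$, replacing $x$ by $x^p$ multiplies the $j$-th term by $p^{j+1}$. So each term is separately a coboundary. The proof below extends this to all cocycles.
\end{Example}

\subsection{The filtration by leading zeros}
For $m\geq2$ and $1\leq d\leq m$ put $\CD_dP_m=\tau_{m-d}(\CW_d)$, and put $\CD_0=0$. This is an increasing filtration by (\ref{shift}).

If $v$ is any word of length $d$ in $F$, then $I(0;0^{m-d}v;b)\in\CD_dP_m$. Indeed, this element vanishes if $b=0$ or $v=0^d$. Otherwise, scale the first non-zero letter to $1$. Next, $I(a;v;b)=I(c;v;b)-I(c;v;a)$, where $c$ is the first letter of $v$. Translating $c$ to $0$ produces a leading zero. Hence
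\begin{equation}\label{top}
\CD_{m-1}P_m=P_m.
\end{equation}

\begin{Lemma}\label{leading}
The cobracket $\overline\delta$ respects $\CD$. For $w\in\CW_d$ and $k\geq1$, one has modulo $\CD_{d-1}\Lambda^2\Pbar$
$$\overline\delta\,\tau_k(w)\equiv-\sum_{\substack{j+j'=k\\ j,j'\geq1}}\ \sum_{\substack{w=w'w''\\ w',w''\neq\emptyset}}\tau_j(w')\wedge\tau_{j'}(w'').$$
\end{Lemma}

\noindent{\bf Proof.}
Consider a term of (\ref{cobracket}) in which both factors have weight $\geq2$.

Suppose first that the block contains none of the $k$ leading zeros, and has length $q$. Its integral lies in $\CD_{q-1}$ by (\ref{top}). The other factor lies in $\CD_{d-q}$. So the term lies in $\CD_{d-1}$.

Suppose now that the block contains $j\geq1$ leading zeros. Then its integral starts at $0$. It vanishes if it also ends at $0$, or if the block consists of zeros. If the block extends to the end of the word, the other factor vanishes. The remaining terms are the $\tau_{k-j}(w'')\wedge\tau_j(w')$ with $w=w'w''$ and $w',w''$ non-empty. For $j=k$ such a term lies in $\CD_{d-1}$, again by (\ref{top}). \qed

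\subsection{Proof of Theorem \ref{free}}
Let $E=\gr^{\CD}\Pbar$, with components $E_{m,d}=\gr_dP_m$ for $1\leq d<m$. The filtration is finite in each weight. So it suffices to show that $\HH^i(E)$ vanishes for $i\geq2$ in each weight $n$.

Let $E'$ be the quotient of $E$ by the sum of the $E_{m,d}$ with $m>nd$. The condition $m\leq nd$ is stable under addition, so $E'$ is a quotient Lie coalgebra. It agrees with $E$ in weights $\leq n$. For each $d$ it has finitely many components.

Let $Q\CW$ be the Lie coalgebra of indecomposables of $\CW$. By Proposition \ref{stuffle} and Lemma \ref{leading}, the maps
$$-\sum_{k=1}^{(n-1)d}\tau_k:\ \CW_d\longrightarrow\bigoplus_{k=1}^{(n-1)d}E_{d+k,d}$$
define a homomorphism of Lie coalgebras $Q\CW\to E'$. Each $\tau_k$ maps onto its component. By Lemma \ref{eigen}, a suitable polynomial in $\varphi$ preserves one component and kills the others. So the homomorphism is surjective.

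We finish with the dual of the Shirshov--Witt theorem. Let $H$ be the commutative Hopf algebra, graded by $d$, whose Lie coalgebra is $E'$. It is a quotient of $\CW$, so $\CW$ is a cofree $H$-comodule \cite[Theorem 4.7]{MM}. Splitting off the first letter shows that $\CW/\Q$ is a direct sum of copies of $\CW$. Thus
$$0\to\Q\to\CW\to\CW/\Q\to0$$
is an injective resolution of $H$-comodules, and $\HH^i(E')=0$ for $i\geq2$. \qed

\section{Cocycles modulo weight one and $K$-theory}\label{ktheory}

In this section $F$ is any infinite field. Let $\CM=(\Sym V,d)$ be the minimal model of $\CN(F)$. The space $V(1)=\Fx_\Q$ is in degree $1$. Put
$$\Lambda=\Sym V(1),\qquad\Mbar=\CM\otimes_\Lambda\Q.$$
The {\em linear part} of an element of $\Mbar(n)$ is its component in $V(n)$.

\begin{Theorem}\label{linear}
Let $z\in\Mbar(n)$ be a cocycle of degree $i\geq1$, where $n\geq2$. Its linear part lies in $P_n$ if $i=1$, and is zero if $i\geq2$.
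\end{Theorem}

\subsection{A category of test schemes}
For an $n$-dimensional $F$-vector space $W$, let $\Omega(W)$ be the complement in $\P(W)$ of all $F$-rational hyperplanes. It is an affine scheme without $F$-points. It is the limit of the complements $U$ of finitely many hyperplanes. Put $\Omega=\Omega(F^n)$.

Let $\CC$ be the full subcategory of $F$-schemes consisting of $\Omega$ and of all finite products of affine spaces and of schemes $GL_r$ with $r<n$. Let $\CT$ be the quotient of the truncated complex $Q_n(F)^{\geq1}$ by $P_n[-1]$. Thus $\HH^1\CT=L_n(F)/P_n$, and $\HH^i\CT=V^i(n)$ for $i\geq2$.

\begin{Lemma}\label{test}
The projection $Q_n(F)\to\CT$ extends to a natural transformation from $Q_n$ to the constant functor $\CT$ on $\CC^{\rm op}$.
\end{Lemma}

\noindent{\bf Proof.}
If $X\in\CC$ is not $\Omega$, then $Q_n(F)\to Q_n(X)$ is an equivalence, by (N3) and (N4).

Among the $U$, those which are obtained from $\Spec F$ by iterating the construction $X\mapsto U_S$ are cofinal. Indeed, the non-vertical hyperplanes of an affine arrangement are graphs $t=a(x)$. Remove from the base the vertical hyperplanes and the hyperplanes $a=a'$, and continue. So by Proposition \ref{fibration}(a), $\HH^iQ_n(F)\to\HH^iQ_n(\Omega)$ is bijective for $i\geq2$.

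Let $y\in L_n(U)$ and $a,b\in U(F)$. Applying (\ref{values}) on the line through $a$ and $b$, we get $y(b)-y(a)\in P_n$. Hence evaluation at rational points gives well-defined maps $L_n(X)\to L_n(F)/P_n$ for all $X\in\CC$; for $\Omega$ one evaluates on some $U$. These maps are natural. Indeed, a map from $\Omega$ to a scheme of finite type extends to some $U$, and no other object of $\CC$ maps to $\Omega$.

Divide $Q_n(X)^{\geq1}$ by the kernel of evaluation, placed in degree $1$. The result is a functor of $X$, and the canonical map to it from the constant functor $\CT$ is an equivalence. \qed

\medskip
For a functor $\mathcal F$ on $\CC^{\rm op}$, write $|\mathcal F|$ for its homotopy colimit. If $\mathcal F$ is representable, then $|\mathcal F|$ is contractible. If $\mathcal F$ is constant, then $|\mathcal F|$ is its value, since $\CC$ has a final object.

\subsection{Homotopy orbits of $K$-theory}
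The Picard groupoid $\BB=B\Fx$ of $F$ acts on $K(X)$ by the tensor product. For a spectrum $E$ with a $\BB$-action, let $E_\BB$ denote the rationalized homotopy orbits.

The group algebra $\Q[\BB]$ is the free commutative algebra on $\Fx_\Q[1]$. So the algebra map $\Q[\BB]\to K(F)_\Q$ is determined up to homotopy by its effect on $\pi_1$. Under (N2) it is therefore the inclusion $\Lambda\subset\CM$, with weight $j$ shifted by $2j$. It follows that
$$K(F)_\BB\simeq\bigoplus_j\Mbar(j)[2j].$$
The cocycle $z$ defines a class $[z]\in\pi_{2n-i}K(F)_\BB$.

The projection $\CN(X)\to Q_n(X)$ is $\Lambda$-linear, where $\Lambda$ acts on the target through its augmentation. With Lemma \ref{test} it gives a map
$$\lambda:|K|_\BB\longrightarrow\CT[2n].$$
The image of $[z]$ under $\lambda$ is the class of the linear part of $z$ in $\HH^i\CT$. So it suffices to show that $[z]$ vanishes in $|K|_\BB$.

The rank map $K(F)_\BB\to\Q_\BB$ is induced by the augmentation of $\CM$. The complex $\Q\otimes_\Lambda\Q$ has cohomology only in degree $0$. Since $i\geq1$,
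\begin{equation}\label{rank}
\text{the rank map kills }[z].
\end{equation}

\subsection{The rank filtration}
We use Segal's $\Gamma$-spaces \cite{Se}. For a finite set $S$, let $\CX_r(S)$ be the groupoid of $F$-vector spaces $W=\bigoplus_{s\in S}W_s$ of total dimension $\leq r$. A pointed map $S_+\to S'_+$ merges summands, and drops those which go to the base point. Let $K_r$ be the spectrum of this $\Gamma$-space. The group $\BB$ acts on it, and $K(F)$ is the colimit of the $K_r$. This is a version of Rognes' rank filtration \cite{Ro}.

The spectrum $K_r/K_{r-1}$ is the rank $r$ part of the iterated bar construction of $\coprod_jBGL_j(F)$. So its homology in degree $j$ is the $E_\infty$-homology $H^{E_\infty}_{r,j}$. Galatius, Kupers and Randal-Williams \cite[Theorem A]{GKRW} prove that, for an infinite field, $H^{E_\infty}_{r,j}=0$ for $j<2r-2$. Hence $K(F)/K_n$ has no homology below degree $2n$, and the same holds for its homotopy orbits. Since $2n-i<2n$,
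\begin{equation}\label{lift}
[z]\text{ lifts to }(K_n)_\BB.
\end{equation}

\subsection{Adding a generic line}
By (\ref{rank}) and (\ref{lift}), the next proposition proves Theorem \ref{linear}.

\begin{Proposition}
Rationally, the map $K_n\to|K|$ factors $\BB$-equivariantly through the rank map $K_n\to\Q$.
\end{Proposition}

\noindent{\bf Proof.}
For $X\in\CC$ and a finite set $S$ we define three groupoids.
\begin{itemize}
\item $\CX(S)(X)$ consists of the sums $M=\bigoplus_{s\in S}M_s$ of free $\mathcal O(X)$-modules, of total rank $\leq n$.
\item $\CX'(S)(X)$ is the same, but if $M$ has rank $n$ we add a line in $M$. This line must have a generator whose component in each non-zero $M_s$ is part of a basis.
\item $\CY(S)(X)$ consists of the objects $W$ of $\CX_n(S)$, but if $\dim W=n$ we add a map $X\to\Omega(W)$.
\end{itemize}
These are presheaves of $\Gamma$-spaces with a $\BB$-action. Merging summands preserves the condition on the line. When the rank drops, the extra datum is forgotten.

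A map $X\to\Omega(W)$ gives a line in $W\otimes\mathcal O(X)$, with a generator on which every non-zero $F$-linear form is a unit. Such a line satisfies the condition for $\CX'$. So we have an equivariant commutative square, in which $\CX_n$ is a constant presheaf:
$$
\begin{CD}
\CY @>>> \CX'\\
@VVV @VVV\\
\CX_n @>>> \CX.
\end{CD}
$$

The presheaf $\CY(S)$ is a disjoint union of homotopy quotients of representable presheaves, namely $\Omega(W)$ or a point, by the discrete groups ${\rm Aut}(W)$. Hence $|\CY|\to\CX_n$ is an equivalence.

The presheaf $\CX'(S)$ is a disjoint union of presheaves $BG'$, one for each vector $(r_s)$ of ranks. If $\sum r_s<n$, then $G'=\prod GL_{r_s}$. If $\sum r_s=n$, then $G'$ is the stabilizer of the line. As a scheme it is
$$GL_1\times\prod_{r_s>0}\big(GL_{r_s-1}\times\A^{r_s-1}\big).$$
In both cases all powers of $G'$ belong to $\CC$, so $|BG'|$ is contractible. Hence $|\CX'|$ is the discrete $\Gamma$-space of rank vectors with sum $\leq n$. Its spectrum is the $n$-th symmetric product of the sphere spectrum, which is rationally $\Q$.

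The square now shows that $\CX_n\to|\CX|$ factors through the map to rank vectors. Finally, the spectrum of $\CX(-)(X)$ maps naturally and equivariantly to $K(X)$. \qed

\section{Proofs of the main results}\label{end}

\subsection{Proof of Theorem \ref{all}(ii)}
For $n=1$ we have $P_1=L_1(F)$. For $n\geq2$, a class in $CH^n(F,2n-1)$ gives a primitive element $x\in\chi(F)$. By Theorem \ref{linear} its image in $L(F)$ lies in $P_n$. In a connected graded commutative Hopf algebra over $\Q$, the primitive elements map isomorphically to the kernel of the cobracket. Applying this to $\chi^\MP(F)$ and to $\chi(F)$, we get $x\in\chi^\MP(F)$. \qed

\subsection{Proof of Theorem \ref{all}(iii)}
Assume $\HH^i(\Pbar)=0$ for $i\geq2$. Filtering by weight, we get the same vanishing with coefficients in any positively graded comodule. We prove by induction on $n$ that
\begin{equation}\label{goal}
V^1(n)=P_n,\qquad V^i(n)=0\quad\text{for }i\geq2.
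\end{equation}
This is clear for $n=1$. Let $n\geq2$, and let $A\subset\Mbar$ be the sub-DGA generated by the $V(j)$ with $2\leq j<n$. Then $A(n)$ is the space of decomposable elements of $\Mbar(n)$.

By induction, all generators of $A$ have degree $\leq1$. So the ideal $J$ generated by those of degree $\leq0$ is stable under $d$. The complex $(A/J)(n)$ is the weight $n$ part of the standard complex of $\Pbar$, with its first term $P_n$ removed.

Filter $J$ by its powers. Then filter each $J^r/J^{r+1}$ by the total degree $e\leq0$ of the $r$ factors of non-positive degree; the differential does not increase $e$. In weight $n$ and in a given degree, these filtrations are finite. The graded pieces are the weight $n$ parts of standard complexes of $\Pbar$, with coefficients in comodules placed in degree $e$. They have no cohomology in degrees $\geq2$, so neither has $J(n)$. Therefore
\begin{equation}\label{inj}
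\HH^j(A(n))\to\HH^j((A/J)(n))\quad\text{is injective for }j\geq2.
\end{equation}

Let $v\in V^i(n)$ with $i\geq1$. The image of $dv$ in $\Lambda^{i+1}\Pbar$ is a cocycle, hence a coboundary in the standard complex of $\Pbar$. If $i=1$, it is the image of $dy$ for some $y\in P_n$. If $i\geq2$, put $y=0$. In both cases $d(v-y)$ is a coboundary in $(A/J)(n)$. By (\ref{inj}), $d(v-y)=da$ for some $a\in A(n)$. So $v-y-a$ is a cocycle of $\Mbar$ with linear part $v-y$. Theorem \ref{linear} now gives (\ref{goal}).

By (\ref{goal}), $\HH^*\B(\CN(F))=\Sym(V[1])$ vanishes in positive degrees, and $L(F)=P$. The algebra $\chi^\MP(F)$ thus maps onto the indecomposables of $\chi(F)$, and so equals $\chi(F)$. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}
Theorem \ref{main} follows from Theorem \ref{free} and Theorem \ref{all}(iii).

The quadratic closure of a field of characteristic $0$ satisfies (R) with $\ell=2$. The functor $\chi_\cycle$ commutes with filtered unions of fields. This gives Corollary \ref{cor}(a).

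For (b), suppose that $V(j)$ is concentrated in degree $1$ for all $j<n$. Then the decomposable elements of $\CM(n)$ have degree $\geq2$. So $V^i(n)=\HH^i(\CN(F)(n))=0$ for $i\leq0$. By induction and (\ref{goal}), $V=P$, and $\CM$ is the standard complex of $P$. \qed

\end{document}
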